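\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\link}{\operatorname{link}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{rem}{Remark}

\title{Distributed Paging Without Extra Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{distributed paging} problem, files are stored in a network of $n$ processors whose memories hold $m$ files in total. Every file must have at least one copy at all times. Reads and writes arrive online, and a player pays both to serve them and to replicate files. The problem was posed by Bartal, Fiat and Rabani in 1992. Polylogarithmic competitive ratios were known for uniform networks, and for general networks only when the player has larger memories than its offline rival.

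We give a randomized $O(\log n\log m)$-competitive algorithm for every network that uses no extra memory. This matches the $\Omega(\log^2 m)$ lower bound of Bubeck, Coester and Rabani. Our approach builds on Sellke's functional Steiner point, which averages the conjugate points of the work function over the dual unit ball. We let the center of the ball move, so that the dual work function pays for the updates of a separate, lazily maintained solution.
\end{abstract}

\section{Introduction}

Let $(V,d)$ be a metric space whose $n\geq 2$ points are \emph{processors}. Processor $v$ has room for $k_v\geq 1$ files, and $m=\sum_v k_v$ is the total memory. The network stores a set $\cF$ of at most $m$ files. A \emph{configuration} $Q=(Q_f)_{f\in\cF}$ lists the nonempty set $Q_f\subseteq V$ of processors holding each file, with each $v$ in at most $k_v$ of these sets. For nonempty $A,B\subseteq V$, let $\link(A,B)$ be the least length of a forest on $V$ that connects every point of $B$ to some point of $A$.

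In \emph{distributed paging}, also called \emph{constrained file allocation}, a player starts in a given configuration and receives $T$ requests one at a time. A \emph{read} of $f$ at $v$ costs $\link(Q_f,v)=d(v,Q_f)$. A \emph{write} of $f$ at $v$ must reach every copy and costs $\link(v,Q_f)$. Between requests the player may replace $Q$ by any configuration $Q'$ and pay
\[
  D\sum_{f\in\cF}\link(Q_f,Q'_f),
\]
where $D\geq 1$ is the file size. Deleting a copy is thus free. A change of configuration is a single step, so two full processors may exchange files. Let $\OPT$ be the least total cost with the requests known in advance. A randomized online algorithm is \emph{$\alpha$-competitive} if on every fixed request sequence its expected cost is at most $\alpha\cdot\OPT$ plus a constant independent of the sequence.

When memories are unbounded the files do not interact. The resulting \emph{file allocation} problem has worst-case competitive ratio $\Theta(\log n)$ \cite{BFR,ABF03}. Memory bounds make the problem much harder. To create a copy one may have to displace the last copy of another file, and that file must then be given room somewhere else. Bartal, Fiat and Rabani \cite{BFR} introduced the bounded version and showed that its deterministic ratio is $\Theta(m)$ on uniform networks, where all distances are equal. Awerbuch, Bartal and Fiat \cite{ABF93} obtained a logarithmic randomized ratio on the same networks.

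For general networks, the best result we know is also due to Awerbuch, Bartal and Fiat \cite{ABF98}. Their ratio is polylogarithmic in $n$ and in the diameter, but their algorithm needs polylogarithmically more memory than the offline player. Work on related models likewise enlarges the online memories \cite{MVW,LPTV}; see \cite{Bartal} for a survey of the early literature. In the other direction, Bubeck, Coester and Rabani \cite{BCR} derived an $\Omega(\log^2 m)$ lower bound from their disproof of the randomized $k$-server conjecture, and pointed out that no known upper bound matches it.

\paragraph{Main Result}

We match this lower bound on every network, with no extra memory and no dependence on the distances or on $D$. The statement below combines Corollary~\ref{cor:general} with Theorem~\ref{thm:lower}.

\begin{thm}\label{thm:main}
On every network there is a randomized $O(\log n\log m)$-competitive algorithm for distributed paging, and on ultrametrics there is an $O(\log m)$-competitive one. The worst-case randomized competitive ratio over networks with total memory $m$ is therefore $\Theta(\log^2 m)$.
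\end{thm}

The starting point is Sellke's algorithm for chasing convex functions \cite{Sellke}; see also \cite{AGGT}. It tilts the work function by a vector in the dual unit ball and averages the minimizers over the ball. The service cost of this \emph{functional Steiner point} is paid by the growth of the dual work function, which is at most a constant times the offline cost. Its movement cost carries a factor of the dimension. That loss is unavoidable for general convex requests in every norm \cite{Chr}, and our relaxation has dimension $\Theta(nm)$.

We therefore use the Steiner point only as a \emph{forecast} of the offline configuration, and never pay for its movement. The algorithm keeps lazy approximations to a few statistics of the forecast and centers the ball at the gradient of their potential function. The dual work function then pays for all updates of these approximations, as well as for the service cost (Theorem~\ref{thm:steiner}). On a tree embedding of the network, we turn the approximations into a fractional division of memory between duplicates and distinct files. Finally we round this division and place the files.

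Several ingredients have precedents. Threshold coordinates for the amount of a resource in a subtree, and balanced online rounding, come from work on the $k$-server problem \cite{BBMN,BCLLM}. The function $\sigma$ in Section~\ref{sec:exact} is from \cite{BCLLM}. Precisions and shifts that depend on subtree sizes appear in \cite{BCLL,CL}, and splitting an allocation into a baseline and a scale appears in \cite{BC}. That multiplicative slack permits logarithmic ratios is the theme of \cite{BBLS}, and our fixed-point step resembles defensive forecasting \cite{VTS}.

A recent preprint \cite{OAI} gives an $O(\log^2 k)$ bound for the $k$-server problem on all metrics. As we understand it, that argument also steers a fractional allocation using a probability law on offline solutions, and we claim no novelty for this viewpoint. We use none of its results, and we know of no reduction from distributed paging to the $k$-server problem.

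\section{Problem Setup}

\subsection{Notations and Conventions}

We write $a_+=\max(a,0)$, and $\Delta Y=Y^t-Y^{t-1}$ for the change of a quantity at the step under discussion. The letter $C$ and the notation $O(\cdot)$ stand for absolute constants. The notation $O_*(1)$ stands for a quantity bounded independently of the request sequence. For the upper bound we use the least favorable timing: the online player pays for each request before moving, while the offline player may move first.

\subsection{Tree Formulation}

A \emph{tree} $\cT$ is a rooted tree with leaf set $V$ in which every internal node $u$ has at least two children and a height $h_u>0$, at least $12$ times the height of each internal child. We identify a node with the set of leaves below it, so the root is $V$. We write $c\prec u$ when $c$ is a child of $u$, and set $w_c=h_u$ and $k_u=\sum_{v\in u}k_v$. Sums of the form $\sum_u w_u(\cdots)$ omit the root. Let $d_\cT(v,v')$ be the height of the lowest common ancestor of $v\neq v'$, and define
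\[
  \link_\cT(A,B)=\sum_{u:\ u\cap B\neq\emptyset,\ u\cap A=\emptyset}w_u .
\]
This satisfies the triangle inequality. The \emph{tree costs} are obtained by replacing $\link$ with $\link_\cT$.

By \cite{FRT}, after rounding heights up to powers of $12$, every $n$-point metric admits a finitely supported random tree with
\begin{equation}\label{eq:frt}
  d\leq d_\cT\qquad\text{and}\qquad \E\, d_\cT\leq L\cdot d,
\end{equation}
where $L=O(\log n)$. For an ultrametric, rounding alone gives $L=12$.

\begin{prop}\label{prop:tree}
If every tree admits an $\alpha$-competitive algorithm for the tree costs, then any network satisfying \eqref{eq:frt} admits a $2L\alpha$-competitive algorithm.
\end{prop}

\begin{proof}
It suffices to show that $\link\leq\link_\cT$ and $\E\link_\cT\leq 2L\link$. Add the points of $B\setminus A$ to $A$ one at a time, joining each to a $d_\cT$-nearest earlier point. The $d_\cT$-length of the new edge is $w_u$, where $u$ is the highest node containing the new point and no earlier one. These nodes are distinct and are counted in $\link_\cT(A,B)$, which proves the first inequality.

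For the second, orient an optimal forest away from $A$. Every node counted in $\link_\cT(A,B)$ is entered by one of its edges. The nodes entered by an edge $(v,v')$ have total weight at most $2d_\cT(v,v')$.
\end{proof}

From now until Section~\ref{sec:lower} we fix a tree, and all costs including $\OPT$ are tree costs. Our constructions go from the root downward, and the next lemma controls how changes propagate.

\begin{lem}\label{lem:propagate}
Let $\mu_u,\nu_u\geq0$ with $\mu_V=0$. If $\sum_{c\prec u}\mu_c\leq 6\mu_u+\sum_{c\prec u}\nu_c$ for every internal $u$, then $\sum_u w_u\mu_u\leq 2\sum_u w_u\nu_u$.
\end{lem}

\begin{proof}
Multiply by $h_u$, sum over $u$, and use $6h_u\leq w_u/2$ for $u\neq V$.
\end{proof}

\subsection{Forecasts and Plans}

Given a configuration, let $y_{f,u}$ indicate that $Q_f$ meets $u$, and set
\[
  Z_u=k_u-\sum_f y_{f,u},\qquad R_{f,u}=\Big(\sum_{c\prec u}y_{f,c}-1\Big)_+ .
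\]
Thus $Z_u\in\{0,\dots,m\}$ is the memory in $u$ that remains after storing one copy of each file present there. We have $Z_V=m-|\cF|$, and for internal $u$,
\begin{equation}\label{eq:split}
  Z_u=\sum_{c\prec u}Z_c+\sum_f R_{f,u}.
\end{equation}

Encode the configuration by the vector of all $y_{f,u}$ and all indicators $1_{Z_u\geq i}$, for $u\neq V$ and $1\leq i\leq m$. Let $K$ be the convex hull of these vectors, and let $x_0\in K$ encode the initial configuration. A \emph{forecast} is a point $x\in K$. We regard it as the mean of a random configuration and write its coordinates as
\[
  p_{f,u}=\PP[y_{f,u}=1],\qquad p_{u,i}=\PP[Z_u\geq i].
\]
The algorithm will depend only on these coordinates. Let $\|\cdot\|_w$ be the $\ell^1$ norm giving weight $w_u$ to the coordinates of node $u$. If request $t$ concerns file $f$ at processor $v$, define the affine function
\[
  g_t(x)=\sum_{u\ni v}w_u(1-p_{f,u})+1_{\{\text{request $t$ is a write}\}}\sum_{u\not\ni v}w_u\,p_{f,u}.
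\]

\begin{lem}\label{lem:offline}
There is a path $x^*_0=x_0,x^*_1,\dots,x^*_T$ in $K$ with
\[
  \sum_t\Big(g_t(x^*_t)+D\|x^*_t-x^*_{t-1}\|_w\Big)\leq 4\cdot\OPT+O_*(1).
\]
\end{lem}

\begin{proof}
Encode an optimal solution. The two sums in $g_t$ become $\link_\cT(Q_f,v)$ and $\link_\cT(v,Q_f)$. The first is at most twice the second, because the highest node containing $v$ and no copy has a sibling that contains a copy. Next, $|\Delta Z_u|\leq\sum_f|\Delta y_{f,u}|$, so $\|\Delta x^*\|_w\leq2\sum_{u,f}w_u|\Delta y_{f,u}|$. The solution pays $Dw_u$ for each increase of $y_{f,u}$, and increases alternate with decreases.
\end{proof}

\begin{defn}
A \emph{plan} consists of numbers $z_u\geq0$, with $z_V=m-|\cF|$, and numbers $b_{f,u}\in[0,1]$ for $u\neq V$, such that
\begin{align}
  \sum_{c\prec u}z_c+\sum_f\Big(\sum_{c\prec u}b_{f,c}-1\Big)_+&\leq z_u &&\text{for internal }u,\label{eq:A}\\
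  z_u+\sum_f b_{f,u}&\leq k_u&&\text{for }u\neq V.\label{eq:B}
\end{align}
The \emph{movement} of a sequence of plans is $\sum_t\sum_u w_u\big(|\Delta z_u|+\sum_f|\Delta b_{f,u}|\big)$.
\end{defn}

Here $z_u$ is the memory reserved for duplicates inside $u$, and $b_{f,u}$ measures whether $u$ asks for a copy of $f$. A plan need not say where to store a file that nobody asks for.

\section{Recentered Steiner Point and Work Function}\label{sec:steiner}

In this section $K$ is any compact convex subset of a finite-dimensional normed space $X$, with $x_0\in K$, and the requests $g_t:K\to\mathbb R^+$ are continuous and convex. The \emph{work function} on $K$ and its \emph{dual} on $X^*$ are given by $W_0(x)=\|x-x_0\|$ and
\[
  W_t(x)=\min_{x'\in K}\big(W_{t-1}(x')+g_t(x')+\|x-x'\|\big),\qquad
  W^*_t(\theta)=\min_{x\in K}\big(W_t(x)-\langle\theta,x\rangle\big).
\]
Each $W_t$ is $1$-Lipschitz. By induction, $\min W_T$ is at most $\sum_t(g_t(x^*_t)+\|x^*_t-x^*_{t-1}\|)$ for any path $x^*$ in $K$ starting at $x_0$.

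The function $W_t^*$ is finite and concave, hence differentiable almost everywhere. Where it is differentiable, the minimizer in its definition is unique and equals $\theta^*_t=-\nabla W^*_t(\theta)$. The functional Steiner point of \cite{Sellke} is the average of $\theta_t^*$ over the dual unit ball. We halve the radius and free the center.

\begin{defn}
For $a\in X^*$, the \emph{Steiner point centered at $a$} and the averaged dual work function are
\[
  s_t(a)=\avg_{\|\theta\|<1/2}(a+\theta)^*_t,\qquad
  \overline W_t(a)=\avg_{\|\theta\|<1/2}W^*_t(a+\theta),
\]
where the averages are with respect to Lebesgue measure.
\end{defn}

The map $s_t:X^*\to K$ is continuous, being the convolution of a bounded measurable function with a normalized indicator. For $a'=a$, the following lemma is the service cost estimate of \cite{Sellke} in discrete time.

\begin{lem}\label{lem:step}
If $\|a\|\leq1/2$, then for every $a'\in X^*$,
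\[
  \overline W_t(a)\geq\overline W_{t-1}(a')+g_t(s_t(a))+\langle a'-a,s_t(a)\rangle.
\]
\end{lem}

\begin{proof}
Let $\|\theta\|<1/2$ and $x=(a+\theta)^*_t$, and let $x'$ attain the minimum defining $W_t(x)$. Then $W_t(x')\leq W_t(x)-\|x-x'\|$. Since $\|a+\theta\|<1$, the minimality of $x$ forces $x'=x$. Therefore
\[
  W_t^*(a+\theta)=W_{t-1}(x)+g_t(x)-\langle a+\theta,x\rangle
  \geq W^*_{t-1}(a'+\theta)+g_t(x)+\langle a'-a,x\rangle .
\]
Average over $\theta$ and use the convexity of $g_t$.
\end{proof}

We now let an auxiliary state choose the center.

\begin{thm}\label{thm:steiner}
Let $\Xi$ be a compact metric space, $\xi_0\in\Xi$, and $\cU:\Xi\times K\to\Xi$ continuous. Let $\Psi(\xi,x)$ be concave and differentiable in $x$, with $\Psi$ and $\nabla_x\Psi$ continuous and $\|\nabla_x\Psi\|\leq1/2$ on $\Xi\times K$. Then one can choose $x_t\in K$ deterministically and online so that, with $\xi_t=\cU(\xi_{t-1},x_t)$,
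\[
  \sum_{t=1}^T\Big(g_t(x_t)+\Psi(\xi_{t-1},x_t)-\Psi(\xi_t,x_t)\Big)\leq\min_K W_T+O_*(1).
\]
\end{thm}

\begin{proof}
The map $x\mapsto s_t\big(\nabla_x\Psi(\cU(\xi_{t-1},x),x)\big)$ is continuous from $K$ to $K$. Let $x_t$ be a fixed point, which exists by Brouwer's theorem. Put $a_t=\nabla_x\Psi(\xi_t,x_t)$, so that $x_t=s_t(a_t)$ for $t\geq1$, and define
\[
  \Phi_t=\overline W_t(a_t)+\langle a_t,x_t\rangle-\Psi(\xi_t,x_t).
\]
Lemma~\ref{lem:step} and the concavity of $\Psi(\xi_{t-1},\cdot)$ give, respectively,
\begin{align*}
  \Phi_t&\geq\overline W_{t-1}(a_{t-1})+g_t(x_t)+\langle a_{t-1},x_t\rangle-\Psi(\xi_t,x_t),\\
  \langle a_{t-1},x_t\rangle&\geq\langle a_{t-1},x_{t-1}\rangle+\Psi(\xi_{t-1},x_t)-\Psi(\xi_{t-1},x_{t-1}).
\end{align*}
So the $t$-th summand is at most $\Phi_t-\Phi_{t-1}$. Finally $|\Phi_0|=O_*(1)$, and $\Phi_T\leq\min W_T+O_*(1)$ because $K$ and $\Psi$ are bounded.
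\end{proof}

Both values of $\Psi$ in the $t$-th summand are taken at the same point $x_t$. An update of the state is thus paid for whenever it lowers $\Psi$ at the current forecast, however far the forecast has moved.

\section{Competitive Plans}\label{sec:plans}

We return to the polytope of forecasts and prove the following.

\begin{thm}\label{thm:plans}
There is a deterministic online algorithm producing forecasts $x_t$ and plans $(z^t,b^t)$ such that:
\begin{enumerate}
  \item At every time, $1-b_{f,u}\leq12(1-p_{f,u})$, and $b_{f,u}=0$ unless $p_{f,u}\geq1/2$.
  \item The sum of $\sum_tg_t(x_t)$ and $D$ times the movement of the plans is at most $O(\log m)\cdot\OPT+O_*(1)$.
\end{enumerate}
\end{thm}

The choice $z_u=\E Z_u$, $b_{f,u}=p_{f,u}$ is a plan, but it moves whenever the forecast does. We create room for laziness by promising each node somewhat less than $\E Z_u$. The promises become more cautious as we descend the tree.

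\subsection{Cautious Values}

For a bounded random variable $N\in\{0,1,2,\dots\}$, let $M_j(N)=\sum_{i\geq1}\PP[N\geq i]^j$. This is the expected minimum of $j$ independent copies of $N$. For $\lambda\in[2,3]$ set
\[
  \Gamma_\lambda(N)=(3-\lambda)M_2(N)+(\lambda-2)M_3(N).
\]
Clearly $0\leq M_3(N)\leq\Gamma_\lambda(N)\leq\E N$. A minimum of sums is at least the sum of the minima, so for jointly distributed $N,N'$,
\begin{equation}\label{eq:super}
  \Gamma_\lambda(N+N')\geq\Gamma_\lambda(N)+\Gamma_\lambda(N').
\end{equation}
With $\varphi(p)=3p^2-2p^3$ and $\psi(p)=p^2(1-p)$, we can write
\[
  \Gamma_\lambda(Z_u)=S_u-\lambda U_u,\qquad S_u=\sum_i\varphi(p_{u,i}),\qquad U_u=\sum_i\psi(p_{u,i}).
\]
We think of $S_u$ as a baseline and of $U_u$ as the uncertainty about $Z_u$.

Fix the parameters
\[
  \iota=\frac1{16m^3},\qquad \varepsilon_0=\frac1{12\log_2n},\qquad \lambda_u=2+\frac{\log_2(n/|u|)}{\log_2n}\in[2,3],
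\]
and for $c\prec u$,
\[
  \gamma_c=\log_2(|u|/|c|),\qquad\varepsilon_c=\varepsilon_0\gamma_c\leq\tfrac1{12},\qquad\delta_c=4^{-\gamma_c}.
\]
Then $\lambda_c=\lambda_u+12\varepsilon_c$. For each internal $u$, call one largest child $h$ \emph{heavy} and the others \emph{light}. Light children have $\gamma_c\geq1$. Since $\gamma2^{-\gamma}\leq1$,
\begin{equation}\label{eq:eta}
  \eta_u:=\sum_{\text{light }c\prec u}\varepsilon_c\delta_c\leq\varepsilon_0\sum_{\text{light }c\prec u}2^{-\gamma_c}=\varepsilon_0(1-2^{-\gamma_h})\leq\min(\varepsilon_0,\varepsilon_h).
\end{equation}

\subsection{Trackers}

A \emph{tracker} is a real variable with a \emph{window} and a \emph{potential}, both depending on the forecast. To update it, we move it to the nearest point of its window. Its \emph{gain} is the resulting decrease in potential, with the forecast held fixed. We use two kinds.

\begin{lem}\label{lem:ratio}
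Let $0<\varepsilon\leq1$, $0<\delta\leq1/4$, $B>0$ and $0\leq A\leq B$. Give $q\in[0,2]$ the window $\big[(A/B-\varepsilon\delta)_+,\ (1+\varepsilon)A/B\big]$ and the potential
\[
  \frac4\varepsilon\Big[qB-\big((1+\tfrac\varepsilon2)A+(1-\tfrac\varepsilon2)\delta B\big)\ln(q+\delta)\Big].
\]
Then an update gains at least $B|\Delta q|$. The potential is linear in $(A,B)$, with coefficients of absolute value at most $\frac6\varepsilon\ln\frac1\delta$ and $\frac4\varepsilon(q+\delta\ln\frac1\delta)$ respectively.
\end{lem}

\begin{proof}
The derivative in $q$ is
\[
  \frac4\varepsilon\cdot\frac{(q+\varepsilon\delta/2)B-(1+\varepsilon/2)A}{q+\delta}.
\]
Above the window $A\leq qB/(1+\varepsilon)$, so the numerator is at least $\varepsilon(q+\delta)B/4$. Below it $A\geq(q+\varepsilon\delta)B$, so the numerator is at most $-\varepsilon(q+\delta)B/2$. This proves the first claim. The second follows from $|\ln(q+\delta)|\leq\ln(1/\delta)$.
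\end{proof}

\begin{lem}\label{lem:level}
Let $0<\varepsilon\leq1$ and $p\in[0,1]$. Give $\pi\in[0,1]$ the window $[p,(1+\varepsilon)p]$ and the potential $\frac{12}\varepsilon(\pi^2-(2+\varepsilon)p\pi)$. Then an update keeps $\pi\in[0,1]$, gains at least $|\Delta\varphi(\pi)|$, and ends with
\[
  0\leq\varphi(\pi)-\varphi(p)\leq12\varepsilon\,\psi(p).
\]
\end{lem}

\begin{proof}
An upward move ends at $p\leq1$. The derivative of the potential is $\frac{24}\varepsilon(\pi-(1+\varepsilon/2)p)$. It is at least $6\pi$ above the window and at most $-6\pi$ below it, while $0\leq\varphi'(\pi)=6\pi(1-\pi)\leq6\pi$. After the update, $0\leq\pi-p\leq\varepsilon p$ and $\varphi'\leq12p(1-p)$ on $[p,\pi]$.
\end{proof}

For internal $u$, let $B_u=\iota+\sum_{c\prec u}U_c$. We attach the following trackers to each child $c\prec u$.
\begin{itemize}
  \item For each file $f$, a tracker $\alpha_{f,c}$ from Lemma~\ref{lem:ratio} with $(A,B,\varepsilon,\delta)=(1-p_{f,c},1,1,\iota)$. Put $\beta_{f,c}=(1-3\alpha_{f,c})_+$.
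  \item For each $i\leq m$, a tracker $\pi_{c,i}$ from Lemma~\ref{lem:level} with $(p,\varepsilon)=(p_{c,i},\varepsilon_0/12)$. Put $\widehat S_c=\sum_i\varphi(\pi_{c,i})$.
  \item If $c$ is light, a tracker $q_c$ from Lemma~\ref{lem:ratio} with $(A,B,\varepsilon,\delta)=(U_c,B_u,\varepsilon_c,\delta_c)$.
\end{itemize}
Using $(1-3(1-p))_+\leq p^3$, we see that after an update
\begin{align}
  1-6(1-p_{f,c})&\leq\beta_{f,c}\leq p_{f,c}^3+3\iota,\label{eq:beta}\\
  0&\leq\widehat S_c-S_c\leq\varepsilon_0U_c,\label{eq:S}\\
  U_c-\varepsilon_c\delta_cB_u&\leq q_cB_u\leq(1+\varepsilon_c)U_c.\label{eq:q}
\end{align}
In particular the $q_c$ of the light children of any node sum to at most $2$. Let $\Xi$ be the set of tracker values in their stated ranges that have this last property, and let $\cU$ update all trackers. The map $\cU$ is continuous because $B_u\geq\iota$. We start from a state $\xi_0$ already updated for $x_0$.

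Let $G_c^t$ be the total gain at step $t$ of the trackers attached to $c$. The two lemmas give
\begin{equation}\label{eq:gain}
  G_c^t\geq\tfrac13\sum_f|\Delta\beta_{f,c}|+|\Delta\widehat S_c|+1_{\{c\text{ light}\}}\,B_u(x_t)\,|\Delta q_c|.
\end{equation}

\begin{prop}\label{prop:gain}
Forecasts can be chosen deterministically and online so that
\[
  \sum_t\Big(g_t(x_t)+D\sum_cw_cG^t_c\Big)\leq O(\log m)\cdot\OPT+O_*(1).
\]
\end{prop}

\begin{proof}
Let $\Psi_0(\xi,x)$ be the sum of all tracker potentials, those attached to $c$ having weight $w_c$. For fixed $\xi$ it is an affine function of the quantities $p_{f,c}$, $p_{c,i}$ and $U_c$. We claim that each has a coefficient of absolute value $O(w_c\log m)$.

For $p_{f,c}$ the bound is $6w_c\ln(1/\iota)$, and for $p_{c,i}$ it is $O(w_c/\varepsilon_0)$. The quantity $U_c$ occurs as $A$ in the potential of $q_c$ when $c$ is light, contributing at most $6w_c\ln(4)/\varepsilon_0$. It also occurs through $B_u$ in the potentials of all light children $c'$ of the same parent $u$. These have the same weight as $c$, so together they contribute at most
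\[
  w_c\sum_{\text{light }c'\prec u}\frac4{\varepsilon_{c'}}\Big(q_{c'}+\delta_{c'}\ln\frac1{\delta_{c'}}\Big)\leq\frac{4w_c}{\varepsilon_0}(2+\ln4).
\]
The claim follows since $1/\varepsilon_0=O(\log m)$.

On $[0,1]$ we have $|\psi'|\leq1$ and $|\psi''|\leq4$. Hence for a suitable $C$, the function
\[
  \Psi(\xi,x)=D\Big(\Psi_0(\xi,x)-C\log m\sum_cw_c\sum_ip_{c,i}^2\Big)
\]
is concave in $x$, and its partial derivatives in the coordinates of node $c$ are $O(Dw_c\log m)$. So $\|\nabla_x\Psi\|\leq1/2$ in the norm dual to $C'D\log m\,\|\cdot\|_w$, for a large absolute constant $C'$. Apply Theorem~\ref{thm:steiner} with this norm. We have $\Psi(\xi_{t-1},x_t)-\Psi(\xi_t,x_t)=D\sum_cw_cG_c^t$, and Lemma~\ref{lem:offline} bounds $\min W_T$.
\end{proof}

\subsection{Dividing the Memory}

We now compute numbers $\zeta_u$ from the trackers alone, starting with $\zeta_V=m-|\cF|$. Suppose $\zeta_u$ is known. The budget available to the children of $u$, and its shortfall against their baselines, are
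\[
  H=\zeta_u-\sum_f\Big(\sum_{c\prec u}\beta_{f,c}-1\Big)_++3m^2\iota,\qquad r=\Big(\sum_{c\prec u}\widehat S_c-H\Big)_+.
\]
The children share the shortfall roughly in proportion to their uncertainties. Let $\kappa=1+2\varepsilon_0\leq7/6$ and $\bar q=1-\kappa\sum_{\text{light }c\prec u}q_c$. For the light children $c$ and the heavy child $h$, set
\[
  \zeta'_c=\widehat S_c-\kappa rq_c,\qquad \zeta'_h=\widehat S_h-r\bar q+4\iota.
\]
Finally, for every child $c$, set
\[
  \zeta_c=\min\Big(\zeta'_c,\ k_c-\sum_f\beta_{f,c}+3m\iota\Big).
\]

\begin{lem}\label{lem:divide}
At every time $\zeta_u\geq\Gamma_{\lambda_u}(Z_u)\geq0$ for all $u$, and $(\zeta,\beta)$ satisfies \eqref{eq:A} and \eqref{eq:B} up to an additive $\frac1{4m}$. At every step,
\[
  \sum_cw_c|\Delta\zeta_c|\leq C\sum_cw_cG_c^t.
\]
\end{lem}

\begin{proof}
By construction $\sum_{c\prec u}\zeta'_c=\sum_{c\prec u}\widehat S_c-r+4\iota\leq H+4\iota$. So \eqref{eq:A} is violated by at most $3m^2\iota+4\iota\leq\frac1{4m}$, and \eqref{eq:B} by at most $3m\iota\leq\frac1{4m}$.

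We prove the lower bound on $\zeta_u$ by induction. It holds at the root, where $Z_V$ is constant. Assume it at $u$ and write $\lambda=\lambda_u$. By \eqref{eq:beta}, and by \eqref{eq:super} for $\Gamma_3=M_3$,
\[
  \sum_{c\prec u}\beta_{f,c}-1\leq M_3\Big(\sum_{c\prec u}y_{f,c}\Big)-1+3m\iota\leq\Gamma_\lambda(R_{f,u})+3m\iota .
\]
The right side is nonnegative. Summing over $f$ and using \eqref{eq:split} and \eqref{eq:super} gives
\[
  H\geq\Gamma_\lambda(Z_u)-\sum_f\Gamma_\lambda(R_{f,u})\geq\sum_{c\prec u}(S_c-\lambda U_c).
\]
With $e_c=\widehat S_c-S_c$, it follows from \eqref{eq:S} that
\begin{equation}\label{eq:r}
  r\leq\lambda B_u+\sum_{c\prec u}e_c\leq(\lambda+\varepsilon_0)B_u .
\end{equation}

For a light child $c$ we have $\varepsilon_0\leq\varepsilon_c\leq\frac1{12}$. By \eqref{eq:q} and \eqref{eq:r},
\[
  \kappa rq_c\leq(1+2\varepsilon_c)(\lambda+\varepsilon_c)(1+\varepsilon_c)U_c\leq(\lambda+12\varepsilon_c)U_c=\lambda_cU_c .
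\]
Hence $\zeta'_c\geq S_c-\lambda_cU_c$.

For the heavy child, let $U_L$ be the sum of $U_c$ over the light children, so that $B_u=U_h+U_L+\iota$. By \eqref{eq:q}, and since $\eta_u\leq\varepsilon_0$,
\[
  \bar qB_u\leq B_u-\kappa(U_L-\eta_uB_u)\leq(1+\kappa\eta_u)(U_h+\iota)-\tfrac12\varepsilon_0U_L .
\]
If $\bar q\leq0$ then $\zeta'_h\geq S_h$. Otherwise $0<\bar q\leq1$, and \eqref{eq:r} gives
\[
  r\bar q\leq\lambda\bar qB_u+e_h+\varepsilon_0U_L\leq\lambda(1+\kappa\eta_u)(U_h+\iota)+e_h\leq\lambda_hU_h+4\iota+e_h .
\]
The second step uses $\lambda\geq2$, and the third uses \eqref{eq:eta}. In both cases $\zeta'_h\geq S_h-\lambda_hU_h$.

The other term in the minimum defining $\zeta_c$ is at least $k_c-\sum_fp_{f,c}=\E Z_c\geq\Gamma_{\lambda_c}(Z_c)$, by \eqref{eq:beta}. This completes the induction.

It remains to bound the changes. Fix $u$ and let $G=\sum_{c\prec u}G_c^t$. By \eqref{eq:gain}, $|\Delta r|\leq|\Delta\zeta_u|+3G$. By \eqref{eq:r}, $r^t\leq4B_u(x_t)$, so
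\[
  \sum_{\text{light }c}|\Delta(rq_c)|\leq|\Delta r|\sum_{\text{light }c}q_c^{t-1}+r^t\sum_{\text{light }c}|\Delta q_c|\leq2|\Delta r|+4G .
\]
Therefore $\sum_{c\prec u}|\Delta\zeta_c|\leq(1+4\kappa)|\Delta r|+CG\leq6|\Delta\zeta_u|+C'G$. Now apply Lemma~\ref{lem:propagate}.
\end{proof}

\subsection{Exact Feasibility}\label{sec:exact}

To remove the additive errors, define $\sigma(j+s)=j+(2s-1)_+$ for integers $j\geq0$ and $s\in[0,1]$. This function is nondecreasing and $2$-Lipschitz, and it equals $j$ on $[j,j+\frac12]$. It is also superadditive. To check this, consider the fractional parts $s,s'$ of the two arguments. If either is at most $\frac12$, monotonicity suffices. Otherwise $\sigma(s+s')\geq2(s+s')-2=\sigma(s)+\sigma(s')$.

\begin{proof}[Proof of Theorem~\ref{thm:plans}]
Use the forecasts of Proposition~\ref{prop:gain}. Let $N_u\leq2m-1$ be the number of nodes in the subtree of $u$, and set
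\[
  \zeta^+_u=\zeta_u+\frac{N_u}{4m},\qquad z_u=\sigma(\zeta_u^+),\qquad b_{f,u}=\sigma(\beta_{f,u}).
\]
Then $z_V=m-|\cF|$. By Lemma~\ref{lem:divide}, the pair $(\zeta^+,\beta)$ satisfies \eqref{eq:A} exactly, and satisfies \eqref{eq:B} with $k_u+\frac12$ in place of $k_u$. Apply $\sigma$ to both sides of these inequalities. Superadditivity, which also gives
\[
  \Big(\sum_{c\prec u}b_{f,c}-1\Big)_+\leq\sigma\Big(\Big(\sum_{c\prec u}\beta_{f,c}-1\Big)_+\Big),
\]
shows that $(z,b)$ is a plan.

By \eqref{eq:beta}, $1-b_{f,u}\leq2(1-\beta_{f,u})\leq12(1-p_{f,u})$. If $b_{f,u}>0$ then $p_{f,u}^3+3\iota>\frac12$, so $p_{f,u}\geq\frac12$. This proves part 1. By \eqref{eq:gain} and Lemma~\ref{lem:divide}, the movement of the plans is at most $C\sum_t\sum_cw_cG_c^t$. Proposition~\ref{prop:gain} then gives part 2.
\end{proof}

\section{Logarithmic Competitive Ratio on Trees}\label{sec:integral}

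\begin{thm}\label{thm:tree}
For every tree, there is a randomized $O(\log m)$-competitive algorithm for distributed paging with the tree costs.
\end{thm}

Together with Proposition~\ref{prop:tree}, this gives the upper bounds of Theorem~\ref{thm:main}.

\begin{cor}\label{cor:general}
Distributed paging has randomized competitive ratio $O(\log n\log m)$ on every network, and $O(\log m)$ on every ultrametric.
\end{cor}

We first make the plans integral and then realize them by configurations. Each stage loses a constant factor.

\subsection{Rounding a Plan}

Call a random integer \emph{balanced} if it always equals the floor or the ceiling of its mean. The next lemma is proved in the appendix by an exchange argument.

\begin{lem}\label{lem:round}
On a finite probability space, let $\mathsf S$ be a random vector with balanced coordinates, mean $s$ and coordinate sum $\mathsf N$. Let $s'$ be a real vector of the same dimension, and let $\mathsf N'$ be balanced with mean $\sum_js'_j$. On a finite extension of the space there is a random vector $\mathsf S'$ with balanced coordinates, mean $s'$ and coordinate sum $\mathsf N'$, such that
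\[
  \E\|\mathsf S'-\mathsf S\|_1\leq2\|s'-s\|_1+\E|\mathsf N'-\mathsf N|.
\]
\end{lem}

\begin{prop}\label{prop:round}
A deterministic sequence of plans $(z,b)$ can be converted online into a random sequence of integer-valued plans $(\mathsf z,\mathsf b)$, whose expected movement is at most $C$ times the original movement. At every time $\E(1-\mathsf b_{f,u})\leq2(1-b_{f,u})$, and $\mathsf b_{f,u}=0$ whenever $b_{f,u}=0$.
\end{prop}

\begin{proof}
We maintain balanced random integers $\mathsf z_u$, $\mathsf R_{f,u}$, $\mathsf b'_{f,c}$ and $\mathsf b''_{f,c}$. Their means are $z_u$, $(\sum_{c\prec u}b_{f,c}-1)_+$, $b_{f,c}$ and $b_{f,c}$ respectively. They will satisfy
\[
  \sum_{c\prec u}\mathsf z_c+\sum_f\mathsf R_{f,u}\leq\mathsf z_u,\qquad
  \sum_{c\prec u}\mathsf b'_{f,c}\leq\mathsf R_{f,u}+1,\qquad
  \sum_f\mathsf b''_{f,c}\leq k_c-\mathsf z_c .
\]
The means satisfy these constraints, so we can make each an equality by adding a slack variable with nonnegative mean. Every variable except the constant $\mathsf z_V$ appears on the left of exactly one constraint. We process the constraints from the root downward, so that each right side is determined, and balanced, before we reach it. Lemma~\ref{lem:round} then supplies the new left side. At time $0$ we apply the lemma with $\mathsf S=0$. The algorithm knows the joint law of all variables, so it can sample the new ones conditionally on the old.

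Consider one constraint. Let $\nu$ be the total change of the means on its left side, excluding the slack, and let $\mu$ be the expected change of its right side. The mean of the slack changes by at most $\nu+\mu$. So the variables on the left change by at most $4\nu+3\mu$ in expectation. For the first family this reads
\[
  \sum_{c\prec u}\E|\Delta\mathsf z_c|+\sum_f\E|\Delta\mathsf R_{f,u}|\leq3\E|\Delta\mathsf z_u|+4\sum_{c\prec u}\Big(|\Delta z_c|+\sum_f|\Delta b_{f,c}|\Big).
\]
Lemma~\ref{lem:propagate} bounds $\sum_cw_c\E|\Delta\mathsf z_c|$ by a constant times the movement at this step. The same display then bounds $\sum_{u,f}h_u\E|\Delta\mathsf R_{f,u}|$. The other two families in turn bound the weighted changes of $\mathsf b'$ and $\mathsf b''$. Now $\mathsf b_{f,c}=\mathsf b'_{f,c}\mathsf b''_{f,c}$ has all the required properties.
\end{proof}

\subsection{Placing the Files}

Given an integer-valued plan, say that $c$ \emph{wants} $f$ if $\mathsf b_{f,c}=1$. We assign sets $Y_u\subseteq\cF$ with $|Y_u|\leq k_u-\mathsf z_u$, beginning with $Y_V=\cF$. Fix an order on the children of each node. Once $Y_u$ is known, let $C_f$ be the set of children of $u$ that want $f$, and proceed as follows.
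\begin{enumerate}
  \item If $f\in Y_u$ and $C_f\neq\emptyset$, assign $f$ to every child in $C_f$.
  \item If $f\notin Y_u$, assign $f$ to every child in $C_f$ except the first.
  \item If $f\in Y_u$ and $C_f=\emptyset$, assign $f$ to exactly one child, as a \emph{guest}. Each child keeps as many of its previous guests as still fall under this rule and still fit. The remaining guests go to any children with room.
\end{enumerate}
By \eqref{eq:B}, rules 1 and 2 assign at most $k_c-\mathsf z_c$ files to $c$. By \eqref{eq:A}, the total number of assignments is
\[
  \sum_f(|C_f|-1)_++|Y_u|\leq\Big(\mathsf z_u-\sum_{c\prec u}\mathsf z_c\Big)+(k_u-\mathsf z_u)=\sum_{c\prec u}(k_c-\mathsf z_c).
\]
So all guests fit.

\begin{lem}\label{lem:sets}
Let $\mu_u=|Y_u^t\mathbin{\triangle}Y_u^{t-1}|$. Then $\sum_uw_u\mu_u\leq C\sum_uw_u\big(|\Delta\mathsf z_u|+\sum_f|\Delta\mathsf b_{f,u}|\big)$.
\end{lem}

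\begin{proof}
Fix $u$ and let $J=\mu_u+\sum_{c\prec u}\sum_f|\Delta\mathsf b_{f,c}|$. Changing one element of $Y_u$ or of some $C_f$ changes at most one assignment under rules 1 and 2. It also adds or removes at most one file from the scope of rule 3. A continuing guest moves only when its child loses room, and the total loss of room is at most $J+\sum_{c\prec u}|\Delta\mathsf z_c|$. Each such move changes two sets. Hence $\sum_{c\prec u}\mu_c\leq4J+2\sum_{c\prec u}|\Delta\mathsf z_c|$, and Lemma~\ref{lem:propagate} applies.
\end{proof}

Rule 2 may assign a file to a node far from any existing copy, so we load such copies lazily. Call $(f,u)$ \emph{live} at time $t$ if $f\in Y_u^t$ and at least one of the following holds:
\begin{itemize}
  \item $u$ is the root;
  \item $(f,u)$ was live at time $t-1$;
  \item $(f,u')$ is live at time $t$, where $u'$ is the parent of $u$.
\end{itemize}
Nothing is live before time $0$. Let $Q^t_f$ be the set of leaves $v$ such that $(f,v)$ is live at time $t$.

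By rules 1 and 3, every live internal node has a live child. So $Q_f^t$ meets every node that is live for $f$, and in particular $Q_f^t\neq\emptyset$. Also $|Y_v|\leq k_v$ at each leaf. Thus $Q^t$ is a configuration.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Round the plans of Theorem~\ref{thm:plans} by Proposition~\ref{prop:round}, and follow the configurations $Q^t$. Moving to $Q^0$ costs $O_*(1)$.

We begin with the replication cost. Suppose $u$ meets $Q^t_f$ in a leaf $v'$ but does not meet $Q_f^{t-1}$. No node on the path from $v'$ up to $u$ was live for $f$ at time $t-1$. Since $v'$ is live now, the definition forces each node on this path to be live now. Hence the step costs at most $D$ times the total weight of the newly live pairs. A pair $(f,u)$ becomes live at most once during each stay of $f$ in $Y_u$. By Lemma~\ref{lem:sets} and Proposition~\ref{prop:round}, the expected replication cost is at most $CD$ times the movement of the plans $(z,b)$, plus $O_*(1)$.

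Next we bound the cost of serving request $t$, for $f$ at $v$, in the configuration $Q^t$. If $u$ and all its ancestors below the root want $f$, then $(f,u)$ is live. Weights decrease geometrically along a path, so a read costs at most
\[
  2\sum_{u\ni v}w_u(1-\mathsf b_{f,u}).
\]

A write costs the total weight of the nodes $u\not\ni v$ that meet $Q_f^t$. For such a node, start at a leaf in $u\cap Q^t_f$ and climb as long as the current node holds $f$ as a guest. We stop at a node $u'$ that is the root or wants $f$.

If $u'\subseteq u$, then $p_{f,u}\geq p_{f,u'}\geq\frac12$, so $w_u\leq2w_up_{f,u}$. Otherwise $u$ lies on the unique chain of guests descending from $u'$, and this chain has weight at most $2h_{u'}$. We charge the whole chain at once. If $v\notin u'$, then $u'$ wants $f$, so $2h_{u'}\leq w_{u'}\leq2w_{u'}p_{f,u'}$. If $v\in u'$, then rule 3 was used at $u'$, so the child $c\prec u'$ containing $v$ does not want $f$. In that case $2h_{u'}=2w_c(1-\mathsf b_{f,c})$. Altogether a write costs at most
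\[
  4\sum_{u\not\ni v}w_up_{f,u}+2\sum_{u\ni v}w_u(1-\mathsf b_{f,u}).
\]
Since $\E(1-\mathsf b_{f,u})\leq24(1-p_{f,u})$, either kind of request has expected cost at most $48g_t(x_t)$.

The algorithm actually serves request $t$ in $Q^{t-1}$. By the triangle inequality, this adds at most
\[
  \link_\cT(Q_f^{t-1},Q_f^t)+\link_\cT(Q_f^t,Q_f^{t-1})=\sum_uw_u|\Delta y_{f,u}|,
\]
where $y$ now refers to the online configuration. As $D\geq1$, the sum of these terms is at most twice the replication cost plus $O_*(1)$. Part 2 of Theorem~\ref{thm:plans} completes the proof.
\end{proof}

\begin{rem}
The algorithm computes a fixed point at every step, and we make no claim about its running time. Our argument also leaves open the deterministic competitive ratio on general networks.
\end{rem}

\section{The Matching Lower Bound}\label{sec:lower}

The lower bound is due to \cite{BCR}. We include the short reduction to confirm that it holds in the model above, with either timing convention.

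In the \emph{evader problem}, a player occupies one point of a metric space and pays the distance it travels. Each request names a point, and the player must visit some point other than the one named before the next request arrives. On $n$ points this is equivalent to the $(n-1)$-server problem. The main theorem of \cite{BCR} provides, for every $n$, an $n$-point metric on which its randomized competitive ratio is $\Omega(\log^2n)$.

\begin{thm}[\cite{BCR}]\label{thm:lower}
For every $m\geq2$ there is a network with total memory $m$ on which distributed paging has randomized competitive ratio $\Omega(\log^2m)$.
\end{thm}

\begin{proof}
Take the metric above with $n=m$, all $k_v=1$, $D=1$, and two files $f,f'$. Replace an evader request $v$ by a block of reads of $f$ at $v$. Make the block so long that serving all of it without a copy at $v$ costs at least twice the diameter. An offline evader at $e$ is simulated by $Q_{f'}=\{e\}$ and $Q_f=V\setminus\{e\}$, at no more than twice its cost.

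Conversely, given an online algorithm, keep $Q_{f'}$ in a list and place the evader at its first entry. The length of the list is the sum of the distances between consecutive entries. Insert new copies by depth-first tours of the forest that creates them. This increases the length by at most twice the replication cost. Deletions do not increase the length, and deleting the first entry shortens it by the distance that the evader moves.

If $v\in Q_f$ at some moment of the block, then $v\notin Q_{f'}$ and the evader is away from $v$. Otherwise the reads pay for a round trip. The evader therefore pays at most twice the algorithm's cost plus $O_*(1)$. So an $\alpha$-competitive algorithm yields a $4\alpha$-competitive evader.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:round}}

\begin{proof}
A balanced variable with mean $s_j$ has the law of $\lfloor s_j+\vartheta_j\rfloor$, with $\vartheta_j$ uniform on $[0,1)$. Sample $\vartheta_j$ conditionally on $\mathsf S_j$ and put $\mathsf S^1_j=\lfloor s'_j+\vartheta_j\rfloor$. Then $\mathsf S^1$ has balanced coordinates and mean $s'$, and $\E\|\mathsf S^1-\mathsf S\|_1=\|s'-s\|_1$.

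For a random vector $\mathsf Y$, write $\mathrm{gap}(\mathsf Y)=\sum_j\mathsf Y_j-\mathsf N'$. We have
\[
  \E|\mathrm{gap}(\mathsf S^1)|\leq\|s'-s\|_1+\E|\mathsf N'-\mathsf N|.
\]
Consider all random vectors $\mathsf S'$ with balanced coordinates and mean $s'$ such that
\begin{equation}\label{eq:budget}
  \E\|\mathsf S'-\mathsf S^1\|_1+\E|\mathrm{gap}(\mathsf S')|\leq\E|\mathrm{gap}(\mathsf S^1)|.
\end{equation}
Their joint laws with the existing variables form a nonempty compact set. Choose one that minimizes $\E|\mathrm{gap}(\mathsf S')|$.

Suppose the minimum is positive. The gap is an integer with mean zero, so it is positive on some atom $\omega$ and negative on some atom $\omega'$. Since $\mathsf N'$ is balanced,
\[
  \sum_j\mathsf S'_j(\omega)\geq\mathsf N'(\omega)+1\geq\mathsf N'(\omega')\geq\sum_j\mathsf S'_j(\omega')+1 .
\]
So $\mathsf S'_j(\omega)=\mathsf S'_j(\omega')+1$ for some $j$. Exchange these two values on portions of $\omega$ and $\omega'$ of equal mass $\rho>0$. The law of every coordinate is preserved. The second term of \eqref{eq:budget} falls by $2\rho$ and the first rises by at most $2\rho$, contradicting minimality.

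Hence the gap vanishes. The claimed bound follows from \eqref{eq:budget} and the triangle inequality.
\end{proof}

\end{document}
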